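\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}

\title{On Lines Crossing Pairwise Intersecting Convex Sets:\\ A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Helly's theorem and its fractional version have no general analogues for lines in $\reals^3$. Nevertheless, Rubin ({\it SODA 2026}) proved that among any $n$ pairwise intersecting convex sets in $\reals^3$, some $\Omega(n)$ are crossed by one line.

We give a short and elementary proof of this theorem. It consists of one application of Ramsey's theorem, the antisymmetry of the determinant, and a double count. Together with the KKM theorem and the $\eps$-net theorem, our main lemma also shows that $O(1)$ lines suffice to cross all of the sets, as Rubin conjectured.
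\end{abstract}

\section{Introduction}\label{Sec:Intro}

Write $[n]=\{1,\ldots,n\}$, and let $\binom{S}{k}$ be the family of $k$-element subsets of a set $S$. A line or a plane {\it crosses} a convex set if the two have a common point. A {\it transversal} to a family of sets is a collection of objects that together cross all of its members. All convex sets below are non-empty.

\subsection{Helly-type theorems and line transversals}

By Helly's theorem, finitely many convex sets in $\reals^d$ share a point as soon as every $d+1$ of them do. Katchalski and Liu \cite{KL} showed that if only a fixed fraction of the $(d+1)$-tuples intersect, then some point still lies in a fixed fraction of the sets. From this fractional statement Alon and Kleitman \cite{AKl} derived the $(p,q)$-theorem, which provides a transversal by boundedly many points. Alon and Kalai \cite{AKa} proved both kinds of results for hyperplanes.

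For lines in $\reals^3$ this theory breaks down. Alon, Kalai, Matou\v{s}ek and Meshulam \cite{AKMM} showed that no fractional Helly theorem holds for them. Cheong, Goaoc and Holmsen \cite{CGH} showed that weak $\eps$-nets, the other main ingredient of the Alon--Kleitman method, do not exist for them either.

\subsection{Pairwise intersecting convex sets in $\reals^3$}

A question of Mart\'inez-Sandoval, Rold\'an-Pensado and Rubin \cite{MRR}, in the form stated by B\'ar\'any and Kalai \cite[Section 8]{BK}, asks whether some line must cross a fixed fraction of any finite pairwise intersecting family of convex sets in $\reals^3$. B\'ar\'any \cite{Barany} confirmed this for cylinders and for well-rounded sets. B\'ar\'any, Dillon, P\'alv\"olgyi and Varga \cite{BDPV} treated a 2-colored version in which the sets of each color lie in parallel planes. The general case was settled by Rubin \cite{Rubin}.

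\begin{theorem}[Rubin \cite{Rubin}]\label{Theorem:Main}
For some absolute constant $c>0$, every family of $n$ pairwise intersecting convex sets in $\reals^3$ has at least $cn$ members that are crossed by a single line.
\end{theorem}

Rubin's proof is the only earlier one that we know of. It rests on two structural theorems, each established by Ramsey arguments and a geometric case analysis. The first extracts a subfamily that behaves like a convex chain of lines from any large family of planar convex sets that meet in pairs but not in triples. The second finds a plane that separates a fixed fraction of the pairs in a family of lines in space. These are then combined through the fractional Helly theorems for points and hyperplanes, and the theory of common tangent planes.

\subsection{Our result}

We give a proof of Theorem \ref{Theorem:Main} that needs neither of the two structural theorems, and no Helly-type theorem. The only result that it quotes is Ramsey's theorem.

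Informally, the argument runs as follows. Pick a point $x_{i,j}$ in the intersection of each pair of sets $K_i,K_j$, and associate with any six indices $a_1<\dots<a_6$ the plane through
$$
x_{a_1,a_3},\qquad x_{a_2,a_5},\qquad x_{a_4,a_6}.
$$
In a suitable subfamily, the side of this plane on which $x_{i,j}$ lies depends only on where $i$ and $j$ fall among the six indices. The antisymmetry of the determinant then forces an index $i$ for which $x_{i,j}$ changes sides twice as $j$ grows. Hence the plane crosses two segments within $K_i$. Shifting two of the six indices gives a second plane, which separates these segments. The two planes meet in a line that crosses $K_i$, although {\it neither of them is defined in terms of $i$}. Since this happens in every subfamily of a certain constant size, one such line must work for $\Omega(n)$ indices $i$.

The outer frame of this argument is borrowed. Rubin \cite{Rubin} also applies Ramsey's theorem to subfamilies of constant size and then counts flats that are determined by few sets, a step that he takes from Alon and Kalai \cite{AKa}. Making the signs of determinants homogeneous is an idea that goes back to Erd\H{o}s and Szekeres \cite{ES}; see \cite{BKP} for a version for lines. Our contribution is the sign argument in Lemma \ref{Lemma:Key}.

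With little additional work, the same lemma confirms a stronger statement, which was posed as \cite[Conjecture 6.2]{Rubin}.

\begin{theorem}\label{Theorem:Bounded}
For some absolute constant $C$, every finite family of pairwise intersecting convex sets in $\reals^3$ has a transversal by at most $C$ lines.
\end{theorem}

\subsection{Paper organization}

Section \ref{Sec:Prelim} sets up the notation, and Section \ref{Sec:Main} proves Theorem \ref{Theorem:Main}. Section \ref{Sec:Bounded}, on which that proof does not depend, establishes Theorem \ref{Theorem:Bounded}. Section \ref{Sec:Discussion} contains an extension and open problems.

\section{Preliminaries}\label{Sec:Prelim}

\noindent{\bf Ramsey's theorem.}

\begin{theorem}[\cite{Ramsey}]\label{Theorem:Ramsey}
For all positive integers $k\leq m$ and $r$ there is an integer $R_k(m,r)$ such that, whenever the $k$-subsets of a set of size $R_k(m,r)$ are colored with $r$ colors, some $m$-subset has all of its $k$-subsets colored alike.
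\end{theorem}

\noindent{\bf Witnesses in general position.}
Let $\K=\{K_1,\ldots,K_n\}$ be a family of $n\geq 2$ pairwise intersecting convex sets in $\reals^3$. In proving either theorem we may assume that there are {\it witnesses}
$$
x_{i,j}=x_{j,i}\in K_i\cap K_j\qquad (i\neq j)
$$
such that the witnesses of any four distinct pairs are affinely independent.

The reduction is standard. Choose a point in each $K_i\cap K_j$, and shrink every $K_i$ to the convex hull of its $n-1$ chosen points. The sets are now compact. If no line crosses all the members of some subfamily, then the same holds for their closed $\delta$-neighborhoods when $\delta>0$ is small enough, because the lines that meet a closed ball form a compact space. Replace all the sets by their $\delta$-neighborhoods, with one $\delta$ that works for all of the finitely many subfamilies. A subfamily that can now be crossed by a line could also be crossed by a line originally. Every $K_i\cap K_j$ now has an interior, so the witnesses can be chosen one at a time, each outside the affine hull of any three or fewer earlier ones.

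\medskip
\noindent{\bf Definition.}
For $A=\{a_1<\dots<a_6\}\subseteq [n]$ and $y\in\reals^3$, consider the $4\times 4$ determinant
$$
f_A(y):=\det\begin{pmatrix} x_{a_1,a_3}& x_{a_2,a_5}& x_{a_4,a_6}& y\\ 1&1&1&1\end{pmatrix}.
$$
The function $f_A$ is affine, and its zero set $\pi_A$ is the plane through the three witnesses. By general position, $f_A(x_{i,j})\neq 0$ for all distinct $i,j\notin A$.

\section{Proof of Theorem \ref{Theorem:Main}}\label{Sec:Main}

Put $N:=R_8(65,2^{28})$. We first deduce the theorem from the following lemma, and then prove the lemma. The set $J$ in its statement will matter only in Section \ref{Sec:Bounded}.

\begin{lemma}\label{Lemma:Key}
For every $S\in\binom{[n]}{N}$ there exist $i\in S$ and $A,B\in\binom{S\setminus\{i\}}{6}$ such that $\pi_A\cap\pi_B$ is a line crossing $K_i$.

More precisely, they can be chosen so that $|A\cap B|=4$, and the line crosses $\conv\{x_{i,j}\mid j\in J\}$ for some set $J\subseteq S\setminus(A\cup B\cup\{i\})$ of four indices.
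\end{lemma}

\begin{proof}[Proof of Theorem \ref{Theorem:Main}]
We show that $c=N^{-14}$ works. If $n<N$, a line through any one set will do, so let $n\geq N$. Let $m$ be the largest number of members of $\K$ that are crossed by a line.

Count the pairs $(Q,i)$, with $Q\in\binom{[n]}{N-1}$ and $i\in[n]\setminus Q$, for which $K_i$ is crossed by a line of the form $\pi_A\cap\pi_B$ with $A,B\in\binom{Q}{6}$. By Lemma \ref{Lemma:Key}, every $N$-subset of $[n]$ equals $Q\cup\{i\}$ for one of these pairs. On the other hand, each $Q$ defines at most $N^{12}$ such lines, and each line crosses at most $m$ sets. Therefore
$$
\binom{n}{N}\leq \binom{n}{N-1}\cdot N^{12}\cdot m,
\qquad\text{so that}\qquad
m\geq\frac{n-N+1}{N^{13}}\geq\frac{n}{N^{14}}.
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma:Key}]
A set $A$ of six indices splits the remaining indices into seven {\it gaps}, numbered $0,\ldots,6$: an index $j\notin A$ lies in gap $t$ if exactly $t$ elements of $A$ are smaller than $j$.

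\medskip
\noindent{\bf Step 1: A table of signs.}
Color each set $E=\{e_1<\dots<e_8\}\subseteq S$ by the list of the $28$ signs
$$
\sgn f_{E\setminus\{e_g,e_h\}}(x_{e_g,e_h})\in\{+1,-1\},\qquad 1\leq g<h\leq 8.
$$
Theorem \ref{Theorem:Ramsey} yields $65$ indices in $S$ whose $8$-subsets all have the same color. From now on we use only these indices, and we rename them $1,\ldots,65$ in increasing order.

If $i$ and $j$ lie in gaps $s<t$ of a $6$-set $A$, then they occupy positions $s+1$ and $t+2$ in $A\cup\{i,j\}$. Hence there is a symmetric table of signs $\sigma(s,t)=\sigma(t,s)$, for distinct $s,t\in\{0,\ldots,6\}$, such that for {\it every} $A\in\binom{[65]}{6}$,
\begin{equation}\label{Eq:Table}
\sgn f_A(x_{i,j})=\sigma(s,t)\quad\text{whenever $i$ lies in gap $s$ of $A$ and $j$ lies in gap $t$ of $A$.}
\end{equation}
For $q\in[6]$ and $s\notin\{q-1,q\}$, we say that {\it row $s$ flips at $q$} if $\sigma(s,q-1)\neq\sigma(s,q)$.

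\medskip
\noindent{\bf Step 2: Some row flips twice.}
Fix $A:=\{10,20,30,40,50,60\}$, and let $(p,q)$ be one of the pairs $(1,3)$, $(2,5)$, $(4,6)$. Put $i=10p+1$ and $j=10q\pm1$, and let $A'$ be obtained from $A$ by replacing $10p$ and $10q$ with $i$ and $j$. The determinants $f_A(x_{i,j})$ and $f_{A'}(x_{10p,10q})$ differ by an exchange of two columns, so their signs are opposite. By \eqref{Eq:Table}, the choices $j=10q+1$ and $j=10q-1$ give, respectively,
$$
\sigma(p,q)=-\sigma(p-1,q-1)\qquad\text{and}\qquad \sigma(p,q-1)=-\sigma(p-1,q).
$$
That is, for some signs $\alpha$ and $\beta$,
$$
\begin{pmatrix}\sigma(p-1,q-1)&\sigma(p-1,q)\\ \sigma(p,q-1)&\sigma(p,q)\end{pmatrix}
=\begin{pmatrix}\alpha&\beta\\ -\beta&-\alpha\end{pmatrix}.
$$
If $\alpha\neq\beta$, then rows $p-1$ and $p$ both flip at $q$. If $\alpha=\beta$, then each column of this block contains both signs, and by the symmetry of $\sigma$, rows $q-1$ and $q$ both flip at $p$. Our three pairs thus give three alternatives:
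\begin{center}
\begin{tabular}{llcl}
(i)& rows $0$ and $1$ flip at $3$, & or & rows $2$ and $3$ flip at $1$;\\
(ii)& rows $1$ and $2$ flip at $5$, & or & rows $4$ and $5$ flip at $2$;\\
(iii)& rows $3$ and $4$ flip at $6$, & or & rows $5$ and $6$ flip at $4$.
\end{tabular}
\end{center}
In the first case of (ii), one of the rows $1,2$ receives a second flip from (i). In the second case, one of the rows $4,5$ receives a second flip from (iii). Either way, some row $s$ flips at two distinct places, which we now call $q$ and $r$.

\medskip
\noindent{\bf Step 3: Two flips give a line.}
Put $i:=10s+5$, which lies in gap $s$ of $A$, and $J:=\{10q\pm1,10r\pm1\}$. The set $K_i$ contains the segments
$$
I_q:=\conv\{x_{i,10q-1},x_{i,10q+1}\}\qquad\text{and}\qquad I_r:=\conv\{x_{i,10r-1},x_{i,10r+1}\}.
$$
As row $s$ flips at $q$ and at $r$, the function $f_A$ changes sign along each of them. Pick points $y\in I_q\cap\pi_A$ and $z\in I_r\cap\pi_A$.

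We obtain $B$ from $A$ by moving two elements. Moving $10q$ to $10q+2$ puts both of the indices $10q\pm1$ in gap $q-1$, whereas moving it to $10q-2$ puts both in gap $q$. Since row $s$ flips at $q$, one of these moves puts them in a gap $t$ with $\sigma(s,t)=+1$; make that move. Likewise, move $10r$ to $10r+2$ or $10r-2$ so that both of the indices $10r\pm1$ land in a gap $t'$ with $\sigma(s,t')=-1$. The two moves do not interfere with each other, and $i$ stays in gap $s$.

By \eqref{Eq:Table}, $f_B$ is positive at both ends of $I_q$ and negative at both ends of $I_r$, so $f_B(y)>0>f_B(z)$. Thus $\pi_B$ differs from $\pi_A$ and crosses the segment $yz\subset\pi_A$. It follows that $\pi_A\cap\pi_B$ is a line, and that it crosses
$$
yz\subseteq\conv\{x_{i,j}\mid j\in J\}\subseteq K_i.
$$
Finally, $|A\cap B|=4$, and the sets $\{i\}$, $J$ and $A\cup B$ are pairwise disjoint.
\end{proof}

\section{Proof of Theorem \ref{Theorem:Bounded}}\label{Sec:Bounded}

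Let us call the convex hull of at most four points a {\it tetrahedron}. The line of Lemma \ref{Lemma:Key} crosses a tetrahedron within $K_i$, and the line and the tetrahedron are defined by disjoint sets of indices. This lets us use ordinary $\eps$-nets instead of the unavailable weak ones. (Portal and Rubin \cite{PR} also pass to objects of bounded complexity, in a problem on splitting point sets by flats.) We replace the linear programming duality of \cite{AKl} by a fixed-point argument of the kind that produces symmetric equilibria in games \cite{Nash}.

We need two classical results. Let $\Delta$ denote the simplex of probability vectors $\nu=(\nu_1,\ldots,\nu_n)$.

\begin{theorem}[Knaster, Kuratowski and Mazurkiewicz \cite{KKM}]\label{Theorem:KKM}
Let $F_1,\ldots,F_n$ be closed subsets of $\Delta$. If every $\nu\in\Delta$ belongs to some $F_i$ with $\nu_i>0$, then $F_1\cap\dots\cap F_n\neq\emptyset$.
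\end{theorem}

\begin{theorem}[The $\eps$-net theorem \cite{HW}, for lines and tetrahedra]\label{Theorem:Net}
For every $\eps>0$ there is an integer $t(\eps)$ such that the following holds for any finitely supported probability distribution on the lines of $\reals^3$: the tetrahedra that are crossed by a random line with probability at least $\eps$ have a transversal by $t(\eps)$ lines.
\end{theorem}

The general $\eps$-net theorem gives such a bound for every set system of finite VC-dimension. It applies here because the relation ``a line crosses a tetrahedron'' is a fixed semialgebraic condition on the coordinates of the two objects; see \cite[Sections 10.2--10.3]{Matousek}.

\begin{proof}[Proof of Theorem \ref{Theorem:Bounded}]
For $u=(u_1,\ldots,u_8)\in[n]^8$, let
$$
\ell(u):=\pi_{\{u_1,\ldots,u_6\}}\cap\pi_{\{u_3,\ldots,u_8\}}
$$
if the entries of $u$ are distinct and this intersection is a line. Otherwise let $\ell(u)$ be the $z$-axis. For each $i$ fix any point $x_{i,i}\in K_i$, and for $v\in[n]^4$ let
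$$
T_i(v):=\conv\{x_{i,v_1},\ldots,x_{i,v_4}\}\subseteq K_i.
$$
Call the $13$-tuple $(i,u,v)$ {\it good} if $\ell(u)$ crosses $T_i(v)$. By Lemma \ref{Lemma:Key}, any $N$ distinct indices include $13$ distinct ones that form a good tuple in some order.

For $\nu\in\Delta$, let $P_i(\nu)$ be the probability that $(i,u,v)$ is good when the twelve entries of $u$ and $v$ are drawn independently from $\nu$. This is a polynomial in $\nu$. Put $\eps:=1/(2N^{13})$, and consider the closed sets
$$
F_i:=\{\nu\in\Delta\mid \nu_i\geq N^{-2}\ \text{ or }\ P_i(\nu)\geq\eps\}.
$$

We check that they satisfy the hypothesis of Theorem \ref{Theorem:KKM}. Let $\nu\in\Delta$. There is nothing to prove if some $\nu_i\geq N^{-2}$. Otherwise, draw $N$ indices independently from $\nu$. They are distinct with probability at least $1-\binom{N}{2}N^{-2}\geq 1/2$, and in that case some $13$ of the draws, suitably ordered, form a good tuple. There are at most $N^{13}$ ordered choices of $13$ different draws, and each of them is good with probability exactly $\sum_i\nu_iP_i(\nu)$. By the union bound, $\sum_i\nu_iP_i(\nu)\geq\eps$. Hence $P_i(\nu)\geq\eps$ for some $i$ with $\nu_i>0$, as required.

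Now fix $\nu\in F_1\cap\dots\cap F_n$. At most $N^2$ indices satisfy $\nu_i\geq N^{-2}$, and we spend one line on each of the corresponding sets. Every other index satisfies $P_i(\nu)\geq\eps$. Since $u$ and $v$ are independent, for each such $i$ there is a fixed $v$ for which the random line $\ell(u)$ crosses the tetrahedron $T_i(v)\subseteq K_i$ with probability at least $\eps$. The distribution of $\ell(u)$ does not depend on $i$, so by Theorem \ref{Theorem:Net} some $t(\eps)$ lines cross all of these tetrahedra. The theorem follows with $C=N^2+t(\eps)$.
\end{proof}

\section{Discussion}\label{Sec:Discussion}

\noindent{\bf Families with the $(p,2)$-property.}
Both theorems remain true, with constants that depend on $p$, if we assume only that some two among any $p$ of the sets intersect. Choose witnesses just for the intersecting pairs (retaining an additional point of each set in the reduction of Section \ref{Sec:Prelim}), and use only those planes and tetrahedra whose witnesses exist. Any $N'=R_2(\max\{N,p\},2)$ of the sets include $N$ that intersect pairwise. Lemma \ref{Lemma:Key} therefore holds with $N'$ in place of $N$, and the two deductions from it go through as before.

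\medskip
\noindent{\bf Open problems.}
\begin{enumerate}
\item Like the constant in \cite{Rubin}, ours come from hypergraph Ramsey numbers, and we have made no attempt to optimize them. An example of Darrow, described in \cite{Barany}, shows that $c\leq 4/5$ and $C\geq 2$. What are the best values of $c$ and $C$?

\item The 2-colored conjecture of \cite{MRR} concerns two families in $\reals^3$ in which only sets from different families are required to intersect. It asks for a line that crosses a fixed fraction of one of the families. Our argument does not settle it, since Lemma \ref{Lemma:Key} assumes a witness for every pair of indices.
\end{enumerate}

\end{document}
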